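# The rainbow matching conjecture for all large matchings and all uniformities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $s_0$ such that the rainbow matching conjecture of Aharoni–Howard and Huang–Loh–Sudakov holds for all $s\ge s_0$, all $k$ and all $n\ge ks$. In particular, the Erdős Matching Conjecture holds for all $s\ge s_0$, with no dependence on $k$. We deduce that a constant quantile share is universally feasible in fair division.

## 1. Introduction

A *rainbow matching* of $\mathcal F_1,\dots,\mathcal F_s\subseteq\binom{[n]}k$ is a choice of pairwise disjoint sets $A_i\in\mathcal F_i$. There is none if all the families equal the *cover* $\mathcal A$, or all equal the *clique* $\mathcal K$, where
$$\mathcal A=\Big\{A\in\tbinom{[n]}k:A\cap[s-1]\ne\emptyset\Big\},\qquad \mathcal K=\tbinom{[ks-1]}k .$$
Aharoni and Howard [1] and Huang, Loh and Sudakov [14] conjectured that, for $n\ge ks$, families larger than both always have a rainbow matching. The case $\mathcal F_1=\dots=\mathcal F_s$ is the Erdős Matching Conjecture of 1965.

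**Previous results.** The rainbow conjecture is known for $k=2$ (Akiyama and Frankl [2]) and for $k=3$ with $n$ large (Gao, Lu, Ma and Yu [10]). For general $k$ it is known in the following ranges:

- $n>3k^2s$ (Huang, Loh and Sudakov [14]);
- $n>12ks\log(e^2s)$ (Frankl and Kupavskii [8]);
- $n\ge Cks$ (Keevash, Lifshitz, Long and Minzer [17]);
- $n>3eks$ with $s$ large (Kupavskii [18]);
- $n>2ks$ with $s\ge s_0(k)$ (Lu, Wang and Yu [19]).

For a single family, Frankl and Kupavskii [9] proved the conjecture for $n\ge\frac53ks$ and $s$ above an absolute constant. For $s$ large *in terms of $k$*, Cao, Liu and Zhang [6] reached $n\ge(k+0.6)s$ when $k\geq5$, and Chi, Sun and Wang [7] then covered all $n$.

**Theorem 1.** *There is an absolute constant $s_0$ such that the following holds for all $s\ge s_0$, $k\ge1$ and $n\ge ks$. If $\mathcal F_1,\dots,\mathcal F_s\subseteq\binom{[n]}k$ and*
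$$|\mathcal F_i|>\max\left\{\binom nk-\binom{n-s+1}k,\ \binom{ks-1}k\right\}\quad\text{for all }i,$$
*then these families have a rainbow matching.*

This is new for every fixed $k\ge4$. Since $s_0$ does not depend on $k$, it is also new for a single family. The proof does not give an explicit $s_0$, and it leaves the case $s<s_0$ open.

The uniformity in $k$ settles a problem of Babichenko, Feldman, Holzman and Narayan [4]. Suppose that $s$ agents have monotone valuations $v_i$ on the subsets of a finite set of goods. Let $R$ contain each good independently with probability $1/s$. A bundle $S$ is *$q$-fair* for agent $i$ if $\mathbb P(v_i(R)\le v_i(S))\ge q$.

**Corollary 2.** *There is an absolute $q>0$ such that every instance has an allocation that is $q$-fair for all agents. For $s\ge s_0$ one may take $q=(1-1/s)^{s-1}$, which is optimal.*

The existence of such a constant $q$ was previously known only conditionally on the rainbow conjecture [4, 16].

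**Method.** We follow the scheme that Guo, Lu and Peng [11] used for anti-Ramsey numbers of matchings in 3-graphs. One proves stability, finds a small rainbow matching that leaves the extremal structure, and completes it in the dense part. To make this work when $k$ is arbitrarily large compared with $s$, we add three ingredients:

- a sharp tail bound for infinitely divisible laws (Section 3);
- a dimension-free rounding argument based on Gaussian geometry (Sections 4 and 5);
- a random greedy construction of the small matching (Section 6).

The link between matchings and tail bounds comes from [3], and our use of Kneser graph eigenvalues follows [9]. Besides textbook results, we use the next two theorems.

**Theorem A** (Chi, Sun and Wang [7]). *Let $k\ge2$ and $0<x<1/k$. If $W_1,\dots,W_k\geq0$ are i.i.d. with mean at most $x$, then*
$$\mathbb P\Big(\sum W_j\ge1\Big)\le\max\{1-(1-x)^k,(kx)^k\}.$$
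*Equality is possible only for the laws $(1-x)\delta_0+x\delta_1$ and $(1-kx)\delta_0+kx\delta_{1/k}$.*

Theorem A is needed only for bounded $k$.

**Theorem B** (Borell [5]). *Let $\gamma$ be a nondegenerate centred Gaussian measure on $\mathbb R^N$, and let $\Phi$ be the standard normal distribution function. Borel sets $E,E'$ of positive measure satisfy*
$$\Phi^{-1}(\gamma(E+E'))\ge\Phi^{-1}(\gamma(E))+\Phi^{-1}(\gamma(E')).$$

We write $\mu(\mathcal F)=|\mathcal F|/\binom nk$ and $x_\pm=\max\{\pm x,0\}$. The symbol $\mathrm{Po}(c)$ denotes a Poisson variable of mean $c$.

## 2. Reductions

A family is *shifted* if replacing an element of a member by a smaller element outside that member always gives a member. Simultaneous shifting preserves sizes and creates no rainbow matching [14]. We may therefore work with shifted families.

**Lemma 3.** *Shifted families have a rainbow matching if there are $A_i\in\mathcal F_i$ with*
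$$\sum_i|A_i\cap[x]|\le x\qquad\text{for all }x\in[n].\tag{1}$$

*Proof.* List the $ks$ elements of the $A_i$, with multiplicity, in nondecreasing order. By (1), the $r$th entry is at least $r$. Replace it by $r$. The resulting sets are disjoint, and they lie in the respective families by shiftedness. ∎

We also note that
$$|\mathcal A|\ge|\mathcal K|\qquad\text{if }k\ge2,\ s\ge5,\ n\ge(k+1)s.\tag{2}$$
It suffices to check $n=(k+1)s$. There $\mu(\mathcal K)\le(\frac k{k+1})^k\le\frac49$ and $1-\mu(\mathcal A)\le\frac49e^{1/s}\le\frac59$.

**Lemma 4.** *It suffices to prove Theorem 1 for $k\ge2$ and $n<(k+2)s$.*

*Proof.* For $k=1$, choose the elements greedily. If $n\ge(k+2)s$, put $k'=\lfloor n/s\rfloor-1$, and let $\mathcal F_i'$ consist of the $k'$-sets containing a member of $\mathcal F_i$.

Fewer than $\binom{n-s+1}k$ of the $k$-sets lie outside $\mathcal F_i$. By the Kruskal–Katona theorem, fewer than $\binom{n-s+1}{k'}$ of the $k'$-sets lie outside $\mathcal F'_i$. By (2), the $\mathcal F_i'$ satisfy the hypothesis of Theorem 1. A rainbow matching for them gives one for the $\mathcal F_i$. ∎

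## 3. A tail bound for infinitely divisible laws

For $c>0$, let $\mathcal X_c$ be the set of pairs $(X,b)$ with $b\ge0$ such that:

- $X$ is integrable, infinitely divisible and not almost surely zero;
- its Lévy measure $\Pi$ is supported in $[-b,\infty)$;
- $\mathbb EX\le-cb$.

This class is invariant under positive scaling. We write $\sigma^2$ for the Gaussian variance of $X$.

**Lemma 5.** *Suppose $(X_j,b_j)\in\mathcal X_{c_j}$ and $c_j\to c>0$. After rescaling each pair and passing to a subsequence, $X_j$ converges in law to some $X$ with $(X,b)\in\mathcal X_c$.*

*Proof.* The members of $\mathcal X_c$ are parametrized by
$$\log\mathbb Ee^{itX}=-itcb+\int_{[-b,\infty]}(e^{ity}-1-ity)\frac{1+|y|}{y^2}\,\kappa(dy),$$
where $\kappa$ is a finite measure and $(b,\kappa)\ne(0,0)$. The integrand extends continuously, with values $-t^2/2$ at $0$ and $-it$ at $\infty$. Rescale so that $b+\kappa([-b,\infty])=1$. These parameters form a compact set, and the law depends continuously on $(c,b,\kappa)$. ∎

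Put $c_*=-\log(1-1/e)=0.45867\ldots$

**Proposition 6.** *If $(X,b)\in\mathcal X_c$, then*
$$\mathbb P(X\ge0)\le\max\{1-1/e,\ e^{-c}\}.$$
*Equality implies one of the following, in law:*

1. *$b=0$ and $X=a(\mathrm{Po}(1)-1)$ for some $a>0$;*
2. *$b>0$, $c\le c_*$ and $X=-b\,\mathrm{Po}(c)$.*

The reduction to $c_*$ and the first-order condition below are analogues of steps in [7]. A related second-moment estimate for positive parts appears in [15].

*Proof.* It suffices to treat $c=c_*$. For $c>c_*$, use $\mathcal X_c\subseteq\mathcal X_{c_*}$. For $c<c_*$, subtract an independent copy of $b\,\mathrm{Po}(c_*-c)$. This gives $(X',b)\in\mathcal X_{c_*}$ with $\mathbb P(X'\ge0)\ge e^{c-c_*}\mathbb P(X\ge0)$, and the equality case follows by dividing characteristic functions.

So let $c=c_*$. By Lemma 5 and the portmanteau theorem, $\mathbb P(X\ge0)$ attains a maximum $p$, and $p\ge1-1/e=e^{-c}$. Let $(X,b)$ be any maximizer. Put $q=1-p$ and $G(y)=\mathbb P(X+y\ge0)$. We have $q>0$, since $\mathbb EX\le0$ and $X$ is not almost surely zero.

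**Step 1: optimality conditions.** Every maximizer has $\mathbb EX=-cb$. Otherwise, adding sufficiently rare large positive jumps would increase $p$.

If $b>0$, then $\Pi(\{-b\})\ge c$. Otherwise, choose $0<b'<b$ with $\Pi([-b,-b'))<c$, and raise all jumps below $-b'$ to $-b'$. This gives a maximizer $(X',b')$ with $\mathbb EX'<-cb'$, a contradiction. Hence
$$X=T-bN,$$
where $N=\mathrm{Po}(c)$, and $T$ is independent of $N$, infinitely divisible and centred. Also $\Pi\ne0$, since $p>1/2$.

Multiply the jump intensity by $1+\varepsilon\zeta$, where $\zeta$ is bounded and has compact support away from $0$. At $\varepsilon=0$, the derivative of the probability is $\int\zeta(G-p)\,d\Pi$. It must vanish whenever $\int\zeta y\,d\Pi=0$. So for some $\lambda\ge0$,
$$G(y)=p+\lambda y\qquad\Pi\text{-almost everywhere}.$$
If $\sigma>0$, then $G$ is smooth. Taking an arbitrary $\zeta$ and correcting the mean by a translation then gives $G'(0)=\lambda$.

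For $Y\in\{X,T\}$, put $\nu_Y=\sigma^2\delta_0+y^2\Pi_Y(dy)$, where $\Pi_Y$ is the Lévy measure of $Y$. With $h(y)=\mathbb Ef(X+y)$, we have
$$\operatorname{Cov}(Y,f(X))=\int\frac{h(y)-h(0)}y\,\nu_Y(dy),\tag{3}$$
where the quotient at $0$ means $h'(0)$. To see this, apply Mecke's formula to the jumps with $|y|>\varepsilon$, let $\varepsilon\to0$, and integrate by parts in the Gaussian component. This works for bounded $f$, and also for $f(x)=x_-$ when $X$ has finite variance.

Taking $f=\mathbf 1_{[0,\infty)}$ shows that $\lambda>0$. Rescale so that $\lambda=q$. As $G\le1$, all jumps now lie in $[-b,1]$.

For $f=\mathbf 1_{[0,\infty)}$, the quotient in (3) equals $q$. For $f(x)=x_-$, it is at least $-q$ when $y\ge0$, and at least $-\mathbb P(X<z)=-q(1+z)$ when $y=-z<0$. Therefore
$$\operatorname{Cov}(Y,\mathbf 1_{X\ge0})=q\operatorname{Var}Y,\qquad-\operatorname{Cov}(Y,X_-)\le q(1+b)\operatorname{Var}Y.\tag{4}$$

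Let $v=\operatorname{Var}X$. For $Y=X$, (4) says that $\mathbb EX_-=q(v+cb)$ and $\mathbb EX_-^2-cb\,\mathbb EX_-\le q(1+b)v$. Since $\mathbb EX_-^2\ge(\mathbb EX_-)^2/q$, we obtain
$$v\le1+(1-c)b.\tag{5}$$

**Step 2: the case $b\ge0.58$.** For $Y=T$, (4) gives $-\mathbb E[TX_-]\le(1+b)\mathbb E[T;X\ge0]$. The identities $\mathbb E[Ng(N)]=c\,\mathbb Eg(N+1)$ and $\mathbb ET=0$ give
$$-\mathbb E[TX_-]=\mathbb E[T^2;X<0]+cb\,\mathbb E[T;X\ge b].$$
Let $F(t)=\mathbb P(N\le t)$, so that $\mathbb EF(T/b)=p\ge e^{-c}$. As $1+1/b<2.73$, these relations imply $\mathbb EQ(T/b)\le0$, where
$$Q(t)=t^2(1-F(t))+ctF(t-1)-2.73\,tF(t)+4t+4-4e^cF(t).$$
We have $Q(t)=(t+2)^2$ for $t<0$, and $Q(0)=0$. For $t>0$, the ratio $Q(t)/t$ is at least

- $4-2.73>0$ on $(0,1)$;
- $5-4c+ce^{-c}-3.73(1+c)e^{-c}>0.01$ on $[1,2)$;
- $4-2.73-2(e^c-1)>0.1$ on $[2,\infty)$.

Hence $T\le0$ almost surely, and so $T=0$. This is case 2, with $p=e^{-c}$.

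**Step 3: the case $b<0.58$.** For $\theta\ge0$, put
$$\varphi(\theta)=\mathbb E[e^{-\theta X};X\ge0],\qquad\psi(\theta)=\log\mathbb Ee^{-\theta X}.$$
Then $\psi'=cb+\int\frac{1-e^{-\theta y}}y\,d\nu_X$. For $f(x)=e^{-\theta x}\mathbf 1_{x\ge0}$,
$$h(y)-h(0)=(e^{-\theta y}-1)\varphi+\mathbb E\big[e^{-\theta(X+y)}(\mathbf 1_{X+y\ge0}-\mathbf 1_{X\ge0})\big].$$
The last expectation, divided by $y$, is at most $qe^{\theta y_-}$ for $\nu_X$-almost every $y$. So (3) yields
$$\psi'\varphi-\varphi'\le q\int e^{\theta y_-}\,d\nu_X.\tag{6}$$

Write $x=e^{-\theta}$, and define
$$u=\frac{e^x-1}x,\qquad D=-\frac{du}{d\theta}=e^x-u=1-u(1-x),\qquad\Psi=u\psi'+D-\int e^{\theta y_-}d\nu_X.$$
By (6), the derivative of $(\varphi-qu)e^{-\psi}$ is at least $qe^{-\psi}\Psi$. This function starts at $p-q(e-1)\ge0$. It tends to $0$, because $q>0$ forces $\psi\to\infty$. Hence
$$\int_0^\infty e^{-\psi}\Psi\,d\theta\le0.\tag{7}$$

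On the other hand,
$$\Psi=cbu+(1-v)D+\int\Big[u\frac{1-e^{-\theta y}}y-e^{\theta y_-}+D\Big]d\nu_X.$$
For $0\le y\le1$ and $\theta>0$, the bracket is nonnegative and vanishes only at $y=1$. If $b=0$, then (5) and (7) force $\nu_X=\delta_1$. This is case 1, with $p=1-1/e$.

Suppose that $0<b<0.58$, and put $H=u(\theta-1+x)\geq0$. For $y=-z\in[-b,0)$, the bracket equals
$$(u-z)\frac{e^{\theta z}-1}z-1+D\ \ge\ H-b\theta.$$
By (5) we have $v<1.32$, and
$$\Psi\ge b\,(L-1.32R_+),\qquad\text{where }L=u-(1-c)e^x,\quad R=\theta-H/0.58.$$

The function $L$ increases with $\theta$, since all its nonconstant Taylor coefficients in $x$ are negative. The function $R$ is concave. Indeed, $H'=1-D(\theta+x)$, and both $D/x$ and $x(\theta+x)$ decrease with $\theta$. Direct evaluation gives the following values, to within $0.0002$.

| $\theta$ | $0$ | $0.25$ | $0.5$ | $0.7$ |
|---|---|---|---|---|
| $L$ | $0.2468$ | $0.3342$ | $0.3823$ | $0.4056$ |
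| $R$ | $0$ | $0.1748$ | $0.2474$ | $0.2611$ |

Also $-0.01<R'(0.7)<0$. Thus $R$ increases on $[0,0.5]$, and $R<0.27$ everywhere. It follows that $L>1.32R_+$ on each of $[0,0.25]$, $[0.25,0.5]$ and $[0.5,\infty)$. This contradicts (7). ∎

## 4. A one-sided Gaussian coupling

**Lemma 7.** *For each $\varepsilon>0$ there is $K$ with the following property. For $1\le k\le n/2$, a uniform $k$-subset $A$ of $[n]$ can be coupled with a Brownian bridge $B$ so that, with probability at least $1-\varepsilon$,*
$$S_A(x):=|A\cap[x]|-\frac{kx}n\le\sigma B(x/n)+K\qquad(x=0,\dots,n),$$
*where $\sigma^2=k(1-k/n)$.*

*Proof.* Throughout, $C$ denotes absolute constants. Put $p=k/n$, $\tau(x)=p\min\{x,n-x\}$ and $a_x=n/(n-x)$.

For $x<n$, the process $a_xS_A(x)$ is a martingale with increments $a_x(\mathbf 1_{x\in A}-p_x)$, where
$$p_x=p-\frac{S_A(x-1)}{n-x+1}.$$
The Skorokhod embedding [12, Theorem A.1] represents it as $W(T_x)$ for a Brownian motion $W$. The increment $T_x-T_{x-1}$ has conditional mean $a_x^2p_x(1-p_x)$ and second moment at most $Ca_x^4p$. Put
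$$u_x=p(1-p)xa_x=p(1-p)\sum_{y=1}^xa_ya_{y-1}.$$
Then $W(u_x)/a_x=\sigma B(x/n)$ for a Brownian bridge $B$.

We have $\operatorname{Var}S_A(y)\le\tau(y)$. So when $\tau(x)\ge1$, Doob's inequality gives
$$\mathbb E\max_{y\le x}|T_y-u_y|\le C\Big(p\sum_{y\le x}a_y^4\Big)^{1/2}+\sum_{y\le x}a_y^2\frac{\sqrt{\tau(y-1)}+1}{n-y+1}\le Ca_x^2\sqrt{\tau(x)}.$$

Consider the $x$ in one half of $[n]$ with $R\le\tau(x)<2R$, where $R\ge1$. Let $a$ be the largest $a_x$ on this block. On the block, $a_x\ge a/2$ and $u_x\le Ca^2R$. By Markov's inequality, both of the following hold outside an event of probability $CR^{-1/20}$:

- $|T_x-u_x|\le a^2R^{3/4}$ throughout the block;
- the Brownian motion $t\mapsto W(a^2Rt)/(a\sqrt R)$ has $\frac25$-Hölder constant at most $R^{1/20}$ on $[0,C+1]$.

In that case $|S_A(x)-\sigma B(x/n)|\le2R^{0.45}$ on the block.

Sum the failure probabilities over dyadic $R\ge R_0(\varepsilon)$. On $\{\tau<R_0\}$, the suprema of $|S_A|$ and $|\sigma B|$ have expectations bounded in terms of $R_0$. Hence, for some $K_0=K_0(\varepsilon)$, with probability at least $1-\varepsilon/2$,
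$$S_A(x)\le\sigma B(x/n)+2\tau(x)^{0.45}+K_0\qquad\text{for all }x.$$

Finally, put $h(t)=2(\tau(nt)^{0.45}-R_1^{0.45})_+$. Since $\sigma^2\ge k/2$, we have $\sigma^{-2}\int_0^1h'(t)^2dt\le CR_1^{-0.1}$. By the Cameron–Martin theorem, for large $R_1=R_1(\varepsilon)$, the process $B+h/\sigma$ can be coupled to equal a Brownian bridge with probability at least $1-\varepsilon/2$. This bridge works, with $K=K_0+2R_1^{0.45}$. ∎

## 5. Stability

From now on $s\to\infty$ along a sequence, and $k$ and $n$ may depend on $s$.

**Proposition 8.** *Let $k\ge2$, $n\ge ks$ and $n/s-k\to c\in[0,\infty)$. Suppose that shifted families $\mathcal F_1,\dots,\mathcal F_s$ have no rainbow matching, and*
$$\min_i\mu(\mathcal F_i)\ge\max\{\mu(\mathcal A),\mu(\mathcal K)\}-o(1).$$
*Then, along a subsequence, there is $\delta\to0$ such that $\mu(\mathcal F_i\triangle\mathcal M)\le\delta$ for all but $\delta s$ indices. Here either $\mathcal M=\mathcal A$ and $c>0$, or $\mathcal M=\mathcal K$ and $c\le1/2$.*

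*Proof.* If $c=0$, then $\mu(\mathcal K)\to1$ and we are done. Let $c>0$. We may assume that $k\to\infty$ or that $k$ is fixed. The limit $p_*$ of $\max\{\mu(\mathcal A),\mu(\mathcal K)\}$ is then, respectively, the bound in Proposition 6 or the bound in Theorem A with $x=1/(k+c)$.

We use a dichotomy. If $V_1,\dots,V_s$ are nonempty finite subsets of a fixed bounded set in $\mathbb R^r$, then one of the following holds.

**(P)** There are $v_i\in V_i$ with $\sum_i v_i\le O(1)$ in every coordinate.

**(D)** There is a nonzero $\alpha\ge0$ such that the numbers $\tau_i=\min_{v\in V_i}\alpha\cdot v$ have positive sum.

Indeed, if $\sum_i\operatorname{conv}V_i$ meets the nonpositive orthant, the Shapley–Folkman lemma gives (P). Otherwise, a separating hyperplane gives (D).

**Step 1: $k\to\infty$.** Fix a small $\varepsilon\in(0,c/2)$, and take $K$ from Lemma 7. Fix a large integer $M$, and put $T=M\varepsilon$. We take $T$ large in terms of $\varepsilon$, and in particular $T^{1/3}>K+c+2$. Put $x_j=\lfloor j\varepsilon n/k\rfloor$. The *pattern* $\omega$ of a set $A$ consists of the counts
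$$N_j=|A\cap[x_j]|,\qquad N_j'=|A\cap(n-x_j,n]|\qquad(1\le j\le M).$$
For uniform $A$, the counts in the $2M$ cells converge to independent $\mathrm{Po}(\varepsilon)$ variables.

Let $\mu_i(\omega)=\mathbb P(A\in\mathcal F_i\mid\omega)$. Call $\omega$ *admissible* for $i$ if $N_2=0$, $N_M+N_M'\le3T$ and $\mu_i(\omega)\ge4\varepsilon$. The other patterns contribute $O(\varepsilon)$ to $\mu(\mathcal F_i)$, so admissible patterns exist. Define
$$\ell_j=(1-T^{-2/3})(j-2)_+\varepsilon,\qquad r_j=(1+T^{-2/3})j\varepsilon,$$
$$c'=c-2\varepsilon,\qquad z_i(\omega)=\Phi^{-1}(\mu_i(\omega)-3\varepsilon).$$
Let $V_i$ consist of the vectors
$$\big((N_j-\ell_j)_{3\le j\le M},\ (r_j-c'-N_j')_{1\le j\le M},\ -z_i(\omega)\big)$$
for the patterns admissible for $i$.

*We show that (P) fails for large $s$.* Suppose it holds with patterns $\omega_i$. Any sets $A_i$ with these patterns satisfy (1) near both ends:

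- For $x\le x_2$, the sum in (1) is zero.
- For $x_{j-1}<x\le x_j$ with $3\le j\le M$, it is at most $s(j-2)\varepsilon+O(1)\le x_{j-1}$.
- For $n-x_{j+1}\le x\le n-x_j$ with $0\le j<M$, it is at most $s(k+c-(j+2)\varepsilon)+O(1)\le n-x_{j+1}$.

Identify the middle interval $(x_M,n-x_M]$ with $[n']$. Let $\mathcal H_i$ be the family of traces on it of the members of $\mathcal F_i$ with pattern $\omega_i$. This family has uniformity $k_i=k-O(1)$ and density at least $\mu_i(\omega_i)$.

Put $\sigma^2=k(1-k/n')$, and let $\gamma$ be the law of $(\sigma B(y/n'))_{0<y<n'}$. Replacing $k$ by $k_i$ changes $\sigma$ by $o(1)$. So Lemma 7 shows that
$$E_i=\{g\in\mathbb R^{n'-1}:S_H\le g+K+1\text{ for some }H\in\mathcal H_i\}$$
has $\gamma(E_i)\ge\mu_i(\omega_i)-2\varepsilon$. Consequently $\Phi^{-1}(\gamma(E_i))\ge z_i(\omega_i)+\varepsilon$.

The numbers $z_i(\omega_i)$ are bounded, and their sum is at least $-O(1)$. Sort them and assign them alternately to two groups. In each group, the sum of the $z_i(\omega_i)+\varepsilon$ is positive. By Theorem B, the Minkowski sum of the $E_i$ in each group has measure greater than $1/2$. So one of these two sums meets the negative of the other.

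Thus there are $g_i\in E_i$ with $\sum_i g_i=0$. They give sets $A_i\in\mathcal F_i$ with patterns $\omega_i$ whose middle traces $H_i$ satisfy $\sum_iS_{H_i}\le s(K+1)$.

On the middle interval, $|A_i\cap[x]|$ equals $S_{H_i}(x-x_M)$ plus the linear interpolation between $N_M$ and $k-N'_M$. By (P) with $j=M$, the average of these linear parts is at most $kx/n-T^{1/3}+c+o(1)$. So the sum in (1) is at most $skx/n\le x$. Lemma 3 gives a rainbow matching, a contradiction.

*Hence (D) holds.* Write its weights as $\alpha_j,\alpha_j',\alpha_0$. Now give the pattern independent Poisson cell counts with $\mathbb EN_j=\ell_j$ and $\mathbb EN'_j=r_j$. This changes its law by at most $2\varepsilon+O(T^{-1/6})+o(1)=O(\varepsilon)$ in total variation. With an independent standard normal variable $Z$, put
$$X=\sum_j\alpha_j(N_j-\ell_j)+\sum_j\alpha'_j(r_j-c'-N'_j)-\alpha_0Z.$$
Then $(X,\sum_j\alpha_j')\in\mathcal X_{c'}$. Positive jumps come from points in the left cells, and negative jumps from points in the right cells. Their absolute sizes are nonincreasing towards the middle.

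If $\omega$ is admissible for $i$, then $Z\le z_i(\omega)$ implies $X\ge\tau_i$. Therefore, for every $i$ and every set $\mathcal P$ of patterns,
$$\mu(\{A\in\mathcal F_i:\omega(A)\in\mathcal P\})\le\mathbb P(X\ge\tau_i,\ \omega\in\mathcal P)+O(\varepsilon).\tag{8}$$

**Step 2: $k$ fixed.** Put $\varepsilon=1/M$ and $x_j=\lfloor jn/M\rfloor$. The pattern now consists of $N_j=|A\cap[x_j]|$ for $j\le M$. Let $V_i$ consist of the vectors
$$\big(N_j-(j-2)(k+c)/M\big)_{3\le j\le M}$$
of the members of $\mathcal F_i$ with $N_2=0$. As above, (P) implies (1), so (D) holds. Normalize so that $\sum_j\alpha_j(j-2)(k+c)/M=1$.

Put $w(l)=\sum_{j\ge l}\alpha_j$. Choose cells $U_1,\dots,U_k$ independently and uniformly from $\{3,\dots,M\}$. Then $w$ is nonincreasing, $\mathbb Ew(U_1)=M/((M-2)(k+c))$, and (8) holds with $X=\sum_jw(U_j)-1$.

**Step 3: the limit.** In both cases, let $\varepsilon\to0$ sufficiently slowly and pass to a subsequence on which $X$ converges in law to some $X_\infty$. In Step 1 we use Lemma 5, rescaling the $\tau_i$ together with $X$. In Step 2 we take a limit of the laws of $w(U_1)$, which has mean at most $x=1/(k+c)$.

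Some $\tau_i$ is positive, so (8) gives $\mathbb P(X_\infty\ge0)\ge p_*$. We are therefore in an equality case of Proposition 6 or Theorem A. Each of these has an atom at $0$, so $\mathbb P(X_\infty>0)<p_*$. Now (8) forces $\max_i\tau_i\le o(1)$. As $\sum_i\tau_i>0$, all but $o(s)$ indices satisfy $\tau_i\ge-o(1)$. Consider these indices.

For $k\to\infty$, recall that convergence of infinitely divisible laws implies convergence of their Lévy measures away from $0$.

- Suppose $X_\infty=a(\mathrm{Po}(1)-1)$. The jumps above $a/2$ come from the cells $3,\dots,j$, where $x_j=(1+o(1))s$. Removing them leaves a variable tending to $-a$. By (8), $\mu(\mathcal F_i\setminus\mathcal A)=o(1)$.
- Suppose $X_\infty=-b\,\mathrm{Po}(c)$, so that $c\le c_*<1/2$. The jumps below $-b/2$ come from the last $(c+o(1))s$ vertices. Removing them leaves a variable tending to $0$. By (8), $\mu(\mathcal F_i\setminus\mathcal K)=o(1)$.

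For fixed $k$, the weight $w$ tends either to $1$ on an initial proportion $x$ of $[n]$, or to $1/k$ on an initial proportion $kx$. It tends to $0$ elsewhere. Then (8) gives the same two conclusions. In the second case $(kx)^k\ge1-(1-x)^k$, that is,
$$k^k\ge(k+c)^k-(k+c-1)^k\ge k(k+c-\tfrac12)^{k-1}.$$
Hence $c\le1/2$.

Finally, $\mu(\mathcal F_i\setminus\mathcal M)=o(1)$ and $\mu(\mathcal F_i)\ge\mu(\mathcal M)-o(1)$ give $\mu(\mathcal F_i\triangle\mathcal M)=o(1)$. ∎

**Corollary 9.** *If $k\ge1$, $n-ks=\Theta(s)$ is positive and $\min_i\mu(\mathcal F_i)\to1$, then there is a rainbow matching for large $s$.*

*Proof.* For $k=1$, choose greedily. Otherwise, shift and apply Proposition 8, noting that $\mu(\mathcal A)$ and $\mu(\mathcal K)$ are bounded away from $1$. ∎

## 6. The exact bound

### 6.1 Deleting random sets

For a function $g$ on $k$-sets or on $(k-1)$-sets, let $\langle g\rangle_W$ be its average over such subsets of $W$. We identify families with their indicator functions.

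Let $|W|=N\ge2k$ and $\varrho=k/(N-k)$. On functions of $k$-sets, the Kneser operator $g\mapsto(A\mapsto\langle g\rangle_{W\setminus A})$ has eigenvalues $(-1)^j\binom kj/\binom{N-k}j$. They are $1$ on constants, $-\varrho$ on centred linear functions, and at most $\varrho^2$ in absolute value on the orthogonal complement. Hence, for $0\le g\le1$ and a uniform $k$-subset $A$ of $W$,
$$\mathbb E\big(\langle g\rangle_{W\setminus A}-\langle g\rangle_W\big)^2\le\varrho^2\langle g\rangle_W.\tag{9}$$

This also holds for $g$ on $(k-1)$-sets: average $g$ over the subsets of each $k$-set. It also holds when $A$ is a uniform $j$-subset of a superset of $W$, with $j\le k$: extend $A\cap W$ randomly to a $k$-subset of $W$ and apply Jensen's inequality.

**Lemma 10.** *Fix $C,\gamma>0$. Let $|W_0|\ge ks/C$ and $1\le D=o(s)$. Choose $A_1,\dots,A_D$ successively, and put $W_r=W_{r-1}\setminus A_r$. Given the past, suppose that either $A_r=\emptyset$, or its law has density at most $Cs/D$ with respect to the uniform law on the $j$-subsets of a superset of $W_{r-1}$, for some $j\le k$. Then, for $0\le g\le1$,*
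$$\mathbb P\big(|\langle g\rangle_{W_D}-\langle g\rangle_{W_0}|>\gamma\big)=O\Big(\frac{\langle g\rangle_{W_0}+\sqrt{D/s}}s\Big).$$

*Proof.* Put $\xi_r=\langle g\rangle_{W_r}$. By (9), the conditional second moment of $\xi_{r+1}-\xi_r$ is $O(\xi_r/(Ds))$. So the predictable part of the Doob decomposition is always $O(\sqrt{D/s})=o(1)$, and $\mathbb E\xi_r\le\xi_0+O(\sqrt{D/s})$. The martingale part therefore has variance $O((\xi_0+\sqrt{D/s})/s)$. Apply Chebyshev's inequality. ∎

In particular, take $O(s)$ functions whose initial averages sum to $o(s)$. With probability $1-o(1)$, none of their averages changes by more than $\gamma$.

**Lemma 11.** *There is $\gamma_0>0$ with the following property. Let $f:\binom Uk\to[0,1]$, and let $A$ be uniform in $\binom Uk$. Suppose that $a=\langle f\rangle_U\le\gamma_0$, that $k/|U|\le\gamma_0$, and that $\mathbb E[f(A)\mid v\in A]\le0.42$ for all $v\in U$. Then*
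$$\mathbb P\Big(\langle f\rangle_{U\setminus A}<a-\frac k{2|U|}\Big)\le\frac a2.$$

*Proof.* Put $N=|U|$. The eigenvalues above give
$$\langle f\rangle_{U\setminus A}=a-\varrho\ell(A)+\eta(A),\qquad\mathbb E\eta^2\le\varrho^4a.$$
Here $\ell(A)=\sum_{v\in A}u_v$ is the centred linear part of $f$, so $\sum_v u_v=0$. For small $\gamma_0$,
$$u_v=\frac{N-1}{N-k}\big(\mathbb E[f\mid v\in A]-a\big)\le0.43,\qquad\frac kN\sum_vu_v^2=\frac{N-1}{N-k}\,\mathbb E\ell^2\le2a.$$
Bennett's inequality applies to sampling without replacement by [13, Theorem 4]. It gives
$$\mathbb P(\ell\ge0.47)\le\Big(\frac{2ea}{0.43\cdot0.47}\Big)^{47/43}\le\frac a4.$$
Also $\mathbb P(|\eta|>0.01\varrho)\le10^4\varrho^2a\le a/4$. Outside these two events, the loss is at most $0.48\varrho\le k/(2N)$. ∎

### 6.2 Proof of Theorem 1

Suppose there are counterexamples with $s\to\infty$. We may assume that they are shifted, that $k\ge2$ and $n<(k+2)s$, and that $n/s-k\to c$. Take $\mathcal M$ and $\delta$ from Proposition 8, with $\delta\ge1/s$. Let $I_0$ be the set of exceptional indices, and put $h=\lceil\sqrt\delta\,s\rceil$. Then $|I_0|\le h=o(s)$ and $h\to\infty$. For every $i$,
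$$|\mathcal F_i\setminus\mathcal M|>|\mathcal M\setminus\mathcal F_i|.\tag{10}$$

**Links.** Define
$$(m_0,J)=\begin{cases}(s-1,\ [s,n])&\text{if }\mathcal M=\mathcal A,\\(ks-1,\ [ks-1-2h])&\text{if }\mathcal M=\mathcal K,\end{cases}\qquad v_0=m_0-2h+1.$$
In both cases $|J|\ge ks/3$ and $\binom{|J|}{k-1}=\Theta\big(\binom nk/s\big)$. For $v\in[m_0]\setminus J$, put
$$\mathcal L_i(v)=\Big\{B\in\tbinom J{k-1}:B\cup\{v\}\in\mathcal F_i\Big\},\qquad\lambda_i(v)=\langle\mathcal L_i(v)\rangle_J.$$
The densities $\lambda_i(v)$ are nonincreasing in $v$. All the sets $B\cup\{v\}$ lie in $\mathcal M$, so
$$\sum_v(1-\lambda_i(v))=O\big(s\,\mu(\mathcal M\setminus\mathcal F_i)\big).\tag{11}$$
In particular, $\lambda_i(v)=1-O(\sqrt\delta)$ for $i\notin I_0$ and $v\le m_0-h+1$.

Let $m\le m_0$ be largest such that $\lambda_i(m)\ge0.01$ for at least $2h$ indices outside $I_0$. Let $I_1$ consist of $2h$ such indices. Put
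$$I_2=[s]\setminus(I_0\cup I_1),\qquad d=m_0+1-m\in[1,h].$$

Assign to each index a family $\mathcal G_i$ on $J$ and, in all but one case, a *pivot* vertex.

| Index | $\mathcal G_i$ | Pivot | $\langle\mathcal G_i\rangle_J$ |
|---|---|---|---|
| $i\in I_2$ | $\mathcal L_i(v_0)$ | $v_0$ | $1-o(1)$ |
| $i\in I_1$ | $\mathcal L_i(m)$ | $m$ | $\ge0.01$ |
| $i\in I_0$, cover case | $\mathcal L_i(h)$ | $h$ | $\ge0.2$ |
| $i\in I_0$, clique case | $\mathcal F_i\cap\binom Jk$ | none | $\ge0.2$ |

For the third row, shiftedness gives $\langle\mathcal F_i\rangle_J\le\lambda_i(h)$. Then (10) and $n\le2ks$ give $2s\lambda_i(h)>(s-h)(1-\lambda_i(h))$. For the fourth row, both $\mathcal F_i$ and $\binom Jk$ have measure at least $e^{-1/2}-o(1)>0.6$.

Call a $k$-set *outer* if it avoids $[m]$ in the cover case, or is not contained in $[m]$ in the clique case. Put $\Omega=(m,n]$ or $\Omega=[n]$, respectively. Let $\mathcal E_i\subseteq\binom\Omega k$ consist of the outer members of $\mathcal F_i$.

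**Claim.** *There are $d$ disjoint outer sets, taken from distinct families, such that deleting their vertices from $J$ changes every average $\langle\mathcal G_i\rangle$ by $o(1)$, uniformly in $i$.*

*Proof.* It suffices to achieve a change of at most $\gamma$, for each fixed small $\gamma>0$.

*Suppose $d=1$.* Choose a uniform member of the largest $\mathcal E_i$. Let $a$ be the density of that family in $\Omega$. By (10), $a>\mu(\mathcal M\setminus\mathcal F_j)$ for all $j$. By (11) and monotonicity,
$$\sum_j(1-\langle\mathcal G_j\rangle_J)=O(hsa+s^2a/h)=o(s^2a).$$
The chosen set has density at most $1/a$ with respect to the uniform law. Apply (9) to the complements of the $\mathcal G_j$. The probability that some average changes by more than $\gamma$ is $o(1)$.

*Suppose $d\ge2$.* A uniform $(k-1)$-subset of $\Omega$ lies in $J$ with probability at least $e^{-1/2}-o(1)>0.605$. In the cover case this probability is in fact $1-o(1)$.

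All non-outer sets lie in $\mathcal M$. So do the outer sets $B\cup\{v\}$ with $B\subseteq J$ and $m<v\le m_0$. Since $|\mathcal F_i|>|\mathcal M|$,
$$\langle\mathcal E_i\rangle_\Omega\ge0.605(d-1)\rho,\qquad\text{where }\rho=\frac k{|\Omega|}\ge\frac1{2s}.\tag{12}$$
For $i\in I_2$, we also have $\langle\mathcal E_i\rangle_\Omega=O(\delta+d/s)=o(1)$.

For $B\in\binom\Omega{k-1}$, put
$$g(B)=\begin{cases}\frac1s|\{i\in I_2:B\in\mathcal L_i(m+1)\}|&\text{if }B\subseteq J,\\1&\text{otherwise.}\end{cases}$$
The maximality of $m$ gives $\langle g\rangle_\Omega\le0.41$. If $B\subseteq J$ and $B\cup\{v\}\in\mathcal E_i$, then $v>m$, so $B\in\mathcal L_i(m+1)$ by shiftedness. Hence, for all $v\in\Omega\setminus B$,
$$\frac1s\sum_{i\in I_2}\mathbf 1_{\mathcal E_i}(B\cup\{v\})\le g(B).\tag{13}$$

We choose the outer sets one at a time. After $r$ steps, let $U_r\subseteq\Omega$ be the set of unused vertices, and put
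$$f_r=\frac1s\sum_{i\in I_2\text{ unused}}\mathbf 1_{\mathcal E_i},\qquad a_r=\langle f_r\rangle_{U_r}.$$
Track the averages on $U_r$ of $g$ and of all $\mathcal E_i$ with $i\in I_2$. Track also the averages on $J\cap U_r$ of the complements of all the $\mathcal G_i$. These averages initially sum to $o(s)$. Stop if any of them has changed by more than $\gamma$.

Until the process stops, and for $r\le d-1$, we maintain
$$a_r\ge(0.6(d-1)-0.55r)\rho\ge0.05(d-1)\rho.\tag{14}$$
For $r=0$, this follows from (12).

By (13) and the stopping rule, Lemma 11 applies to $f_r$ on $U_r$. Choose uniformly a pair $(i,A)$ such that $i\in I_2$ is unused, $A\in\mathcal E_i$, $A\subseteq U_r$, and
$$\langle f_r\rangle_{U_r\setminus A}\ge a_r-\frac k{2|U_r|}.$$
By Lemma 11, such pairs exist, and the law of $A$ has density at most $2/a_r=O(s/d)$. We have $|U_r|=(1-o(1))|\Omega|$. So, unless the process now stops,
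$$a_{r+1}\ge a_r-0.51\rho-2\gamma/s\ge a_r-0.55\rho.$$
This maintains (14).

By Lemma 10 with $D=d$, the probability that the process stops is $o(1)$. This proves the claim. ∎

**Completing the matching.** Fix the outer sets from the claim. For each unused $i\in I_0\cup I_1$ in turn, choose a uniform member of $\mathcal G_i$ on the unused vertices of $J$. There are at most $3h$ steps.

Stop if some $\langle\mathcal G_j\rangle$ changes by more than a small fixed $\gamma$. Until then, each choice has density at most $200$. Apply Lemma 10 with $D=3h$ to the complements of the $\mathcal G_j$. It shows that all these choices can be made while changing every average by $o(1)$.

There remain $s'=(1-o(1))s$ indices, all in $I_2$. Their $(k-1)$-uniform families $\mathcal G_i$ have density $1-o(1)$ on the set $W$ of unused vertices of $J$. Each set chosen so far has at most $k$ vertices, so
$$|W|-(k-1)s'\ge|J|-(k-1)s-o(s).$$
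The right side is $(c+o(1))s$ in the cover case, where $c>0$. It is $(1+o(1))s$ in the clique case. The left side is $O(s)$, because each chosen set has at least $k-1$ vertices and $n-|J|=O(s)$. So Corollary 9 gives disjoint members of the remaining $\mathcal G_i$ inside $W$.

Add to each chosen member of $\mathcal G_i$ its pivot, if it has one. Together with the outer sets, this gives $A_i\in\mathcal F_i$ for every $i$. Their non-pivot elements are all distinct, and at least $2h-1$ pivots equal $m$. We verify (1).

*Cover case.* There are $s-d=m$ pivots, and all other elements exceed $m$. The sum in (1) is:

- zero for $x<h$;
- at most $|I_0|\le h$ for $h\le x<v_0$;
- at most $m-2h+1\le v_0$ for $v_0\le x<m$;
- at most $m+(x-m)$ for $x\ge m$.

*Clique case.* At least $d$ of the $ks$ elements exceed $m=ks-d$, and all pivots lie in $\{v_0,m\}$. The sum in (1) is:

- at most $x$ for $x<v_0$, by distinctness;
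- at most $ks-d-(2h-1)\le v_0$ for $v_0\le x<m$;
- at most $m+(x-m)$ for $x\ge m$.

In both cases Lemma 3 gives a rainbow matching. This contradiction proves Theorem 1. ∎

## 7. Proof of Corollary 2

The reduction follows [4, 16]. Let the goods be $[g]$, and let $\mathcal U_i$ be the family of bundles that are $q$-fair for agent $i$. This family is closed upwards, and $\mathbb P(R\notin\mathcal U_i)<q$.

Let $s\ge s_0\ge5$ and $q=(1-1/s)^{s-1}$. Put $n=(k+1)s$ and
$$\mathcal F_i=\Big\{A\in\tbinom{[n]}k:A\cap[g]\in\mathcal U_i\Big\}.$$
As $k\to\infty$ with $s$ fixed, $\mu(\mathcal F_i)\to\mathbb P(R\in\mathcal U_i)>1-q$, while $\mu(\mathcal A)\to1-q$. By (2) and Theorem 1, there is a rainbow matching for large $k$. Its traces on $[g]$ are disjoint fair bundles, and the remaining goods may be assigned arbitrarily.

With $s-1$ goods of value $1$ each, some agent receives nothing. So no larger $q$ is possible.

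For $s<s_0$, a union bound shows that a uniformly random allocation is $(1/s)$-fair for all agents with positive probability. Hence $q=1/s_0$ works for every number of agents. ∎
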